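\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Weak Spatial Mixing for Colorings with $\Delta+o(\Delta)$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1997 Salas and Sokal showed that for $q>2\Delta$, a distant boundary condition has almost no effect on the color of a vertex in a random proper $q$-coloring of a graph of maximum degree $\Delta$. In 2002 Jonasson proved that $q\ge\Delta+1$ suffices on trees. The same threshold is conjectured for all graphs, where the best bound has been $1.809\Delta$. We prove the conjecture asymptotically: for $q\ge\Delta+O(\Delta^{9/10})$, on every graph and under every boundary condition, the color of a vertex is uniform up to an error exponentially small in its distance to the boundary. Moreover, every Gibbs measure is invariant under all permutations of the colors, and random colorings are nearly equitable on every set far from the boundary. The proof hides two color classes in a common random environment and establishes spatial mixing for the resulting hard-core type model.
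\end{abstract}

\maketitle

\section{Introduction}

\subsection{Color Class Sizes and Phase Transitions}
The uniform distribution on proper $q$-colorings treats all colors alike. When there are few colors this symmetry can be unstable, so that a small external field or a distant boundary condition makes some colors much more frequent than others on part of the graph. The color class sizes thus play the role that the magnetization plays in the Ising model.

Kuchukova, Perkins, and Povill \cite{KPP} showed how to use the absence of such a transition algorithmically. For $q\ge2\Delta$ they proved that the partition function with one weight per color has no zeros near $\vec 1$, extending the method of Liu, Sinclair, and Srivastava \cite{LSS}. They deduced a local central limit theorem for the color class sizes and a sampler for equitable colorings. Shao and Shi \cite{ShaoShi} later obtained zero-freeness for $q\ge 11\Delta/6$, and for $q\ge1.809\Delta$ when $\Delta\ge125$. In this paper we determine, up to lower order terms, the number of colors at which symmetry breaking becomes impossible.

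\subsection{Colorings with Boundary Conditions}
\begin{definition}[Boundary conditions]
Let $G=(V,E)$ be a finite or infinite graph of maximum degree at most $\Delta<q$. For a finite set $\Lambda\subseteq V$ and any $\xi\colon V\setminus\Lambda\to[q]$, let $\mu^\xi_\Lambda$ be the uniform distribution on those $\sigma\colon\Lambda\to[q]$ for which no edge meeting $\Lambda$ is monochromatic under $\sigma\cup\xi$.
\end{definition}

The following folklore conjecture, which goes back to the work of Brightwell and Winkler on trees \cite{BW}, asks for \emph{weak spatial mixing} at a vertex.

\begin{conjecture}\label{conj:wsm}
For $q\ge\Delta+1$, the law of $\sigma(v)$ under $\mu^\xi_\Lambda$ tends to the uniform distribution as $\dist(v,V\setminus\Lambda)\to\infty$, uniformly in $G$, $\Lambda$, and $\xi$.
\end{conjecture}

The bound cannot be lowered. For $2\le q\le\Delta$, the $\Delta$-regular tree has a coloring in which the children of each vertex carry all of the other $q-1$ colors, and then every level determines the color of the root.

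Salas and Sokal \cite{SalasSokal} proved the statement for $q>2\Delta$, following an argument of Koteck\'y, and Jonasson \cite{Jon} proved it on regular trees for $q\ge\Delta+1$. Strong spatial mixing is known with roughly $1.763\Delta$ colors on triangle-free graphs \cite{GKM} and with $\Delta+3$ colors on trees, with consequences for graphs of very large girth \cite{CLMM}. For general graphs, the best bound we know of is $1.809\Delta$. It comes from the refinement by Carlson and Vigoda \cite{CV} of Vigoda's coupling \cite{Vig}, through the coupling independence method of Chen, Feng, Guo, Zhang, and Zou \cite{CFGZZ}.

The corresponding question about mixing in time was settled very recently. Yang \cite{Yang} proved rapid mixing of Glauber dynamics for $q\ge(1+1/e+o(1))\Delta$, Boban et al.\ \cite{Boban} for $q\ge(1+o(1))\Delta$, and Mizgerd \cite{Miz} for $q\ge\Delta+2$. (Mizgerd also reports an independent proof by Shao and Shi.) On lattices, mixing in time and mixing in space are closely linked \cite{DSVW}. On graphs of exponential growth a spectral gap does not give spatial mixing: the Ising model on a tree has a gap under every boundary condition in part of its ordered phase \cite{MSW}.

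Our main result proves Conjecture \ref{conj:wsm} asymptotically, with no assumption on the structure of the graph. We write $\sigma_S$ for the restriction of $\sigma$ to $S$, and $d_{\TV}$ for the total variation distance between the laws of two random variables.

\begin{theorem}[Weak Spatial Mixing]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\Delta\ge1$, let $q\ge\Delta+C\Delta^{9/10}$, and put $\gamma=1-\Delta/q$. Let $G$ have maximum degree at most $\Delta$, let $S\subseteq\Lambda$, let $\ell=\dist(S,V\setminus\Lambda)$, and let $\sigma\sim\mu^\xi_\Lambda$ for an arbitrary $\xi$. Then for every permutation $\pi$ of $[q]$,
\[
d_{\TV}(\sigma_S,\pi\circ\sigma_S)\le q^4|S|\,e^{-\gamma\ell/120}.
\]
In particular, if $S=\{v\}$, the law of $\sigma(v)$ is within $q^4e^{-\gamma\ell/120}$ of uniform in total variation.
\end{theorem}

For comparison, the linearized recursion on the regular tree contracts by $(\Delta-1)/(q-1)$ per level, which is $e^{-\Theta(\gamma)}$ for $\Delta<q\le2\Delta$ and $\Delta\ge3$.

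In the next three corollaries, $q$, $\Delta$, $\gamma$, and $G$ are as in Theorem \ref{thm:main}.

\begin{corollary}[No Symmetry Breaking]\label{cor:gibbs}
Every Gibbs measure for proper $q$-colorings of $G$ is invariant under all permutations of the colors. The same holds for the anti-ferromagnetic $q$-state Potts model at every temperature.
\end{corollary}

\begin{corollary}[Color Class Sizes]\label{cor:sizes}
Let $S\subseteq\Lambda$ be nonempty with $\dist(S,V\setminus\Lambda)\ge120\gamma^{-1}\ln(q^5|S|)$. Under any $\mu^\xi_\Lambda$, the number $n_c$ of vertices of $S$ with color $c$ satisfies
\[
\E\big[(n_c-|S|/q)^2\big]\le \frac{2|S|}{q-\Delta}.
\]
\end{corollary}

\begin{corollary}[Small External Fields]\label{cor:fields}
Let $G$ be finite, and give each proper coloring the weight $\prod_u\lambda_{u,\sigma(u)}$, where $\lambda_{u,c}>0$ and $|\ln\lambda_{u,c}|\le h$. Then for all $v$ and $c$,
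\[
\big|\P[\sigma(v)=c]-1/q\big|\le 4q^4h^{\gamma/(240\ln q)}.
\]
\end{corollary}

Theorem \ref{thm:main} shows that the boundary cannot favor one color over another. It does not bound the effect of the boundary on symmetric events such as $\{\sigma(u)=\sigma(v)\}$. It therefore gives neither uniqueness of the Gibbs measure nor a complex zero-free region. We expect both to hold, and we leave them open together with the exact threshold in Conjecture \ref{conj:wsm}.

\subsection{Short Preliminaries: List Colorings and Kempe Swaps}
Boundary conditions are most conveniently handled through lists.

\begin{definition}[Instances and slack]
An \emph{instance} is a finite graph $G=(V,E)$ with lists $L(v)\subseteq[q]$. It has \emph{slack} $s$, a positive integer, if $|L(v)|\ge\deg(v)+s$ for all $v$. We write $\mu$ for the uniform distribution on its proper list colorings, and
\[
k_v(\sigma)=|L(v)\setminus\sigma(N(v))|\ge s,\qquad \bar k_v=\E_\mu[k_v]
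\]
for the number of colors available at $v$ and its mean.
\end{definition}

\begin{definition}[Kempe swaps]
A \emph{swap} of $\sigma$ is a pair $(\alpha,K)$, where $\alpha$ is a set of two colors and $K$ is a component of $G[\sigma^{-1}(\alpha)]$ with $\alpha\subseteq L(v)$ for all $v\in K$. Exchanging the two colors on $K$ gives a proper list coloring $\sigma^{\alpha,K}$.
\end{definition}

Theorem \ref{thm:main} follows from a more general statement, in which only two colors need to look alike near $S$.

\begin{theorem}[Local Symmetry of Two Colors]\label{thm:list}
There is an absolute constant $q_0$ with the following property. Consider an instance with $q\ge q_0$ and slack $s\ge q^{9/10}$, and put $\gamma=s/q$. Let $a\ne b$ be colors, let $S\subseteq V$, and let $\ell\ge0$ be an integer. Suppose that every vertex within distance $\ell$ of $S$ has both or neither of $a,b$ in its list. Then for $\sigma\sim\mu$,
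\[
d_{\TV}\big(\sigma_S,(a\,b)\circ\sigma_S\big)\le\tfrac12q^3|S|\,e^{-\gamma\ell/120}.
\]
\end{theorem}

Until this theorem is proved we fix such an instance, take $q$ to be larger than a suitable absolute constant, and set
\begin{equation}\label{eq:params}
D=\frac{\gamma^2q}{100},\qquad M=\lceil q^{4/9}\rceil,\qquad r=\lceil40/\gamma\rceil,\qquad R=\lceil10r^2\ln q\rceil,\qquad p=e^{-q^{1/3}}.
\end{equation}
We will often use that $q^{-1/10}\le\gamma\le1$, and that a ball of radius $\rho$ has at most $q^\rho$ vertices.

\subsection{Hiding Two Colors}
Yang \cite{Yang} observed that if one color class is recolored at random, then conditionally on the result the erased class is a hard-core model, with activity about $1/k_v$ at $v$. We erase the classes of $a$ and $b$ together, in a way that treats the two colors identically and leaves an explicit conditional distribution. We call the information that remains the \emph{environment}, and the conditional distribution the \emph{hidden model}.

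A boundary condition may affect the environment in ways that we cannot control. However, $a$ and $b$ see the same environment, so the hidden model is exactly symmetric near $S$. It is therefore enough to prove spatial mixing for the hidden model.

Where the environment is typical, we prove coupling independence by adapting the field-flip dynamics that Boban et al.\ \cite{Boban} used for an idealized model with one hidden color. Our version uses the random size threshold of Mizgerd's tree dynamics \cite{Miz}, and it accommodates the extra constraints that arise from hiding two colors.

\subsection{Concentration and Bad Vertices}
On a large graph the environment will have \emph{bad} vertices, for example vertices with unusually few available colors, where this coupling fails. Each vertex is bad with very small probability, but to get an error that tends to zero with the distance we need to control many vertices at once.

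\begin{proposition}[Concentration of Available Colors]\label{prop:conc}
Every vertex satisfies $\Var_\mu(k_v)\le8q/\gamma$. If the vertices of $U\subseteq V$ are pairwise at distance at least $3$, then
\[
\mu\big(k_v\le\bar k_v-D\text{ for all }v\in U\big)\le\exp(-q^{0.34}|U|).
\]
\end{proposition}

We then follow a disagreement outward through separating shells, as in \cite{CFGZZ,ShaoShi}. Far from bad vertices the expected number of disagreements shrinks by a constant factor at each shell. Near a bad vertex we choose a shell that encloses it, so that we pay for it only once.

\subsection{Organization}
Section \ref{sec:conc} proves Proposition \ref{prop:conc} from Mizgerd's three-color inequality, which is the only nonstandard result that we quote. Section \ref{sec:hidden} constructs the hidden model and Section \ref{sec:ci} proves coupling independence for it. Section \ref{sec:mixing} deduces the theorems and corollaries. Figure \ref{fig:outline} shows the dependencies.

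\begin{figure}[ht]
\[
\begin{array}{ccccc}
\text{Three-color inequality}&\longrightarrow&\text{Concentration}&\longrightarrow&\text{Bad vertices are rare}\\
&&\downarrow&&\downarrow\\
\text{Hidden model}&\longrightarrow&\text{Coupling independence}&\longrightarrow&\text{Spatial mixing}
\end{array}
\]
\caption{Structure of the argument}\label{fig:outline}
\end{figure}

\section{Concentration of Available Colors}\label{sec:conc}

\subsection{Overview}
We first obtain a Poincar\'e inequality for all instances with slack. We use it to bound the covariances of the events that block a color. We then show that this bound survives an exponential tilt, which gives a Gaussian bound on the moment generating function.

\subsection{A Poincar\'e inequality for lists}
We recall the notation of \cite{Miz}. Let $H$ be a finite graph in which some vertices are \emph{marked}, and take a uniform proper coloring of $H$. For a pair of colors $\alpha$, condition on the set of vertices colored from $\alpha$ and on the colors of all other vertices. Each component of that set has two colorings, which we encode by independent uniform signs. A function $f$ of the coloring thus has an expansion $\sum_{\cS}\hat f_\alpha(\cS)\chi_\cS$, where $\cS$ ranges over sets of components and $\chi_\cS$ is the product of their signs.

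Call $\cS$ \emph{retained} if one of its components is a tree with no marked vertex. Let $K_\cS$ be a smallest such tree, with ties broken by a fixed order on vertex sets. Define the positive semidefinite operator $\cL_\alpha$ by $\cL_\alpha\chi_\cS=\chi_\cS/|K_\cS|$ for retained $\cS$, and $\cL_\alpha\chi_\cS=0$ otherwise. Let $\partial_HK$ be the set of edges of $H$ leaving $K$.

\begin{lemma}[{Three-color inequality, \cite[Lemma 2.2]{Miz}}]\label{lem:three}
For every $3$-colorable $H$, every choice of marked vertices, and every real function $f$ of a uniform proper $3$-coloring of $H$,
\[
\E\Big[\Big(\sum_\alpha\cL_\alpha f\Big)^2\Big]\ge
\E\sum_\alpha\sum_{\cS\ \mathrm{retained}}\frac{|K_\cS|+2-|\partial_HK_\cS|}{2|K_\cS|^2}\,\hat f_\alpha(\cS)^2.
\]
\end{lemma}

The next lemma is the list version of \cite[Theorem 2.1]{Miz}, and its proof is the same computation.

\begin{lemma}[Poincar\'e inequality]\label{lem:poincare}
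For every instance with $q\ge3$ and slack $s'\ge2$, and every function $f$,
\[
\Var(f)\le\frac1{2s'}\,\E\sum_{(\alpha,K)}\frac{\big(f(\sigma)-f(\sigma^{\alpha,K})\big)^2}{|K|},
\]
where $\sigma$ is a uniform proper list coloring and the sum is over its swaps.
\end{lemma}

\begin{proof}
Form $G^+$ by adding a clique of marked vertices $w_1,\dots,w_q$ and joining $v$ to $w_c$ whenever $c\notin L(v)$. Every unmarked vertex has degree at most $q-s'$ in $G^+$. Consider $\cL=\sum_\alpha\cL_\alpha$ on the proper $q$-colorings of $G^+$.

For disjoint pairs the operators $\cL_\alpha$ commute, so their product is positive semidefinite. Hence, summing over triples of colors $\Gamma$,
\[
\|\cL f\|^2\ge\sum_\Gamma\Big\|\sum_{\alpha\subset\Gamma}\cL_\alpha f\Big\|^2-(q-3)\sum_\alpha\|\cL_\alpha f\|^2.
\]
For each $\Gamma$, condition on the set colored from $\Gamma$ and on the colors outside it, and apply Lemma \ref{lem:three} to the subgraph induced by that set. For a retained $\cS$ with $K=K_\cS$, each edge leaving $K$ is counted by exactly one of the $q-2$ triples containing $\alpha$. Since $K$ is a tree, the total coefficient of $\hat f_\alpha(\cS)^2$ is
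\[
\frac{(q-2)(|K|+2)-|\partial_{G^+}K|-2(q-3)}{2|K|^2}
=\frac{q|K|-\sum_{v\in K}\deg_{G^+}(v)}{2|K|^2}\ge\frac{s'}{2|K|}.
\]
Thus $\cL^2\succeq(s'/2)\cL$.

The operator $\cL$ never changes a marked vertex. We may therefore restrict it to the colorings in which each $w_c$ has color $c$, which are the list colorings of $G$. A function in the kernel of this restriction is unchanged by recoloring a single vertex. Such recolorings connect all list colorings: to give a vertex its target color, first move each neighbor holding that color to another available color, which exists because $s'\ge2$. So the kernel consists of the constants, and $\Var(f)\le(2/s')\langle f,\cL f\rangle$.

Finally, bound $1/|K_\cS|$ by the sum of $1/|K|$ over the components $K\in\cS$ with no marked vertex. These components are exactly those that give swaps, and $\sum_{\cS\ni K}\hat f_\alpha(\cS)^2$ is the conditional mean of $(f(\sigma)-f(\sigma^{\alpha,K}))^2/4$.
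\end{proof}

\subsection{Blocked colors under an exponential tilt}
Fix an order on $V$, a set $U$ as in Proposition \ref{prop:conc}, and a palette $P\subseteq[q]$. A \emph{witness} is a triple $\omega=(v,c,u)$ with $v\in U$, $c\in P\cap L(v)$, and $u\in N(v)$. It \emph{holds} if $u$ is the first neighbor of $v$ with color $c$. Let $Y_\omega$ be the indicator of this event, and let $Y=\sum_\omega Y_\omega$. Thus $Y$ counts the colors of $P$ that are blocked at vertices of $U$.

\begin{lemma}[Covariance of witnesses]\label{lem:witness}
Let $f=\sum_\omega\phi_\omega Y_\omega$ with real coefficients. Then
\[
\Var_\mu(f)\le\frac8\gamma\sum_\omega\phi_\omega^2\,\E Y_\omega.
\]
If $|P|\le s/2$, the same bound holds with $16/\gamma$ in place of $8/\gamma$ after conditioning $\mu$ on any feasible set of witnesses holding.
\end{lemma}

\begin{proof}
The neighborhoods of the vertices of $U$ are disjoint, so a swap $(\alpha,K)$ meets at most $|K|$ of them. In each one, and for each of the two colors, it destroys at most one witness and creates at most one. By Cauchy--Schwarz,
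\[
\frac{\big(f(\sigma)-f(\sigma^{\alpha,K})\big)^2}{|K|}\le4\sum_\omega\phi_\omega^2\,\one[Y_\omega(\sigma)\ne Y_\omega(\sigma^{\alpha,K})].
\]
Swaps are reversible, so creations and destructions contribute equally in expectation.

A swap that destroys $(v,c,u)$ either recolors $u$ or gives color $c$ to another neighbor of $v$. There are at most $q$ swaps of each kind. Lemma \ref{lem:poincare} therefore gives the bound with constant $4\cdot2\cdot2q/(2s)=8/\gamma$.

Conditioning on witnesses fixes the colors of some vertices and removes only colors of $P$ from the other lists. What remains is an instance with slack at least $s-|P|\ge s/2$, and the same argument applies to it.
\end{proof}

The proof of the next lemma follows the trickle-down argument for field dynamics of Chen, Chen, Chen, Yin, and Zhang \cite{CCCYZ}.

\begin{lemma}[Moment generating function]\label{lem:mgf}
If $|P|\le s/2$ and $0\le\theta\le\gamma/32$, then $\E_\mu e^{\theta(Y-\E Y)}\le e^{8q\theta^2|U|}$.
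\end{lemma}

\begin{proof}
For a feasible set $A$ of witnesses, let $\mu_{A,\theta}$ be proportional to $e^{\theta Y}\mu(\,\cdot\mid\text{all of $A$ hold})$. Let $C(\theta)$ be the least nonnegative constant such that
\[
\Var\Big(\sum\phi_\omega Y_\omega\Big)\le C(\theta)\sum\phi_\omega^2\,\E Y_\omega
\]
under $\mu_{A,\theta}$, for all $A$ and $\phi$. There are finitely many $A$, and the supports do not depend on $\theta$, so $C$ is continuous. Lemma \ref{lem:witness} gives $C(0)\le16/\gamma$.

Take $\sigma\sim\mu_{A,\theta+h}$ and $f=\sum\phi_\omega Y_\omega$ with $\sum\phi_\omega^2\E Y_\omega=1$, discarding witnesses of probability zero. Select each witness that holds independently with probability $1-e^{-h}$, and let $A'$ be the selected set. Given $A'$, the law of $\sigma$ is $\mu_{A\cup A',\theta}$. Hence $\E\Var(f\mid A')\le C(\theta)$.

As $h\to0$, the events $A'=\emptyset$ and $|A'|\ge2$ contribute $O(h^2)$ to $\Var(\E[f\mid A'])$. The events $A'=\{\omega\}$ give
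\[
\Var(\E[f\mid A'])=h\sum_\omega\frac{\Cov(f,Y_\omega)^2}{\E Y_\omega}+O(h^2).
\]
Here the implied constants may depend on the instance, but are uniform in $A$ and $\phi$. Call the displayed sum $\Phi$, and put $f'=\sum_\omega Y_\omega\Cov(f,Y_\omega)/\E Y_\omega$. Then
\[
\Phi=\Cov(f,f')\le\sqrt{\Var(f)\Var(f')}\le C(\theta+h)\sqrt\Phi .
\]
By the law of total variance, $C(\theta+h)\le C(\theta)+hC(\theta+h)^2+O(h^2)$. So the upper right derivative of $C$ is at most $C^2$, which gives $C(\theta)\le32/\gamma$ for $\theta\le\gamma/32$.

Since $Y\le s|U|/2$, the second derivative of $\ln\E_\mu e^{\theta Y}$, which is the variance of $Y$ under $\mu_{\emptyset,\theta}$, is at most $16q|U|$ in this range. Integrating twice proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:conc}}
The variance bound is Lemma \ref{lem:witness} with $U=\{v\}$ and $P=[q]$.

For the tail bound, split $[q]$ into $m\le4/\gamma$ palettes of size at most $s/2$. The sum over these palettes of $Y-\E Y$ equals $\sum_{v\in U}(\bar k_v-k_v)$. By convexity and Lemma \ref{lem:mgf},
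\[
\E\exp\Big(\frac\theta m\sum_{v\in U}(\bar k_v-k_v)\Big)\le e^{8q\theta^2|U|}.
\]
Take $\theta=\gamma D/(64q)\le\gamma/32$. Markov's inequality bounds the required probability by
\[
\exp\Big(-\Big(\frac{\theta\gamma D}4-8q\theta^2\Big)|U|\Big)=\exp\Big(-\frac{\gamma^6q}{512\cdot10^4}\,|U|\Big).
\]
This suffices because $\gamma^6q\ge q^{0.4}$. \qed

\section{The Hidden Model}\label{sec:hidden}

\subsection{Erasing two colors}
Let $L'(v)=L(v)\setminus\{a,b\}$. A \emph{trial} at $v$ draws independent uniform colors from $L'(v)$ until it finds one that is not currently on a neighbor of $v$. That color is \emph{accepted}, and $Q_v$ denotes the sequence of rejected draws. At least $s-2$ colors are always acceptable.

\begin{definition}[Environment]
Sample $\sigma\sim\mu$ and proceed as follows.
\begin{enumerate}
\item Go through the vertices colored $a$ or $b$ in increasing order. At each one, run a trial and recolor the vertex with the accepted color. Call the resulting proper coloring $\tau$.
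\item Run a trial at every other vertex, without recoloring it.
\end{enumerate}
The \emph{environment} is $(\tau,(Q_v)_{v\in V})$. We write $\kappa_v=|L'(v)\setminus\tau(N(v))|\ge s-2$.
\end{definition}

The trials in the second step keep the sequences $Q_v$ from revealing which vertices were recolored.

For each $v$ and each $c\in Q_v$, the set $N_c(v)=\{u\in N(v):\tau(u)=c\}$ is nonempty. Let $\cF$ be the family of sets $\{v\}\cup N_c(v)$ with $c\in Q_v$ for which all of $N_c(v)$ comes after $v$ in the order.

\begin{definition}[Sites and admissible sets]
A \emph{site} is a pair $(v,i)$ with $i\in\{a,b\}\cap L(v)$. For a set $X$ of sites, write $X_i=\{v:(v,i)\in X\}$. We call $X$ \emph{admissible} if $X_a$ and $X_b$ are disjoint independent sets and $X_a\cup X_b$ contains no member of $\cF$.
\end{definition}

The distance between two sites is the distance between their vertices. Every subset of an admissible set is admissible, and every minimal non-admissible set has diameter at most $2$.

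\begin{lemma}[Hidden model]\label{lem:hidden}
Given the environment, the set $X=\{(v,\sigma(v)):\sigma(v)\in\{a,b\}\}$ is distributed on the admissible sets with probability proportional to $\prod_{(v,i)\in X}1/\kappa_v$.
\end{lemma}

\begin{proof}
The colorings $\sigma$ that agree with $\tau$ outside their classes $a$ and $b$ correspond to the sets $X$ of sites for which $X_a$ and $X_b$ are disjoint and independent. They all have the same prior probability. Put $H=X_a\cup X_b$. We compute the likelihood of the environment one trial at a time.

For $v\notin H$, the trial produces $Q_v$ with probability $\kappa_v|L'(v)|^{-|Q_v|-1}$.

For $v\in H$, each neighbor of $v$ already has its color under $\tau$ at the time of the trial, except for the later neighbors in $H$, which still have color $a$ or $b$. If some $c\in Q_v$ appears under $\tau$ only on those later neighbors, then $c$ cannot be rejected and the likelihood is zero. Otherwise the trial produces $Q_v$ and accepts $\tau(v)$ with probability $|L'(v)|^{-|Q_v|-1}$.

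The likelihood is therefore zero if $H$ contains a member of $\cF$, and is otherwise proportional to $\prod_{v\in H}1/\kappa_v$.
\end{proof}

\subsection{Bad vertices}
\begin{definition}[Bad vertices and clean sets]
A vertex $v$ is \emph{bad} if at least one of the following holds:
\begin{enumerate}
\item[(B1)] $\kappa_v<\bar k_v-2D$;
\item[(B2)] $Q_v$ has more than $M$ terms;
\item[(B3)] for some color $c$, more than $M$ neighbors $u$ of $v$ have $\tau(u)=c$ or $c\in Q_u$.
\end{enumerate}
A set of sites is \emph{clean} if there is no bad vertex within distance $1$ of it.
\end{definition}

If $\{(v,i)\}$ is clean, then
\begin{equation}\label{eq:Fsmall}
\sum_{F\in\cF:\,v\in F}|F|\le2M(M+1).
\end{equation}
Indeed, at most $M$ of these sets come from $Q_v$, at most $M$ come from a neighbor $u$ with $\tau(v)\in Q_u$, and each has at most $M+1$ elements.

\begin{lemma}[Bad vertices are rare]\label{lem:bad}
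If the vertices of $U$ are pairwise at distance at least $3$, then they are all bad with probability at most $p^{|U|}$.
\end{lemma}

\begin{proof}
Say that $u$ \emph{uses} $c$ if $\sigma(u)=c$ or $c$ is drawn in the trial at $u$. Consider three events at a vertex $v$:
\begin{enumerate}
\item[(i)] $k_v(\sigma)\le\bar k_v-D$;
\item[(ii)] $Q_v$ has more than $M$ terms;
\item[(iii)] some color is used by more than $M$ neighbors of $v$.
\end{enumerate}
If none occurs, then (B2) and (B3) fail. Also at most $2M$ neighbors of $v$ are recolored, so $\kappa_v\ge k_v(\sigma)-2-2M\ge\bar k_v-2D$. Thus $v$ is not bad.

We claim that for $U'\subseteq U$, each of the three events occurs throughout $U'$ with probability at most $\exp(-q^{0.34}|U'|)$. For (i) this is Proposition \ref{prop:conc}. For (ii), the probability at one trial, given everything before it, is at most $(1-(s-2)/q)^M\le e^{-\gamma M/2}$, and $\gamma M\ge q^{31/90}$.

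For (iii), we have $\sigma(u)=c$ with probability at most $1/s$ given all other colors. Given everything before it, the trial at $u$ draws $c$ at most $1/(s-2)$ times in expectation. So $j$ distinct vertices use prescribed colors with probability at most $(1/s+1/(s-2))^j\le(3/s)^j$. The neighborhoods of the vertices of $U'$ are disjoint, so (iii) occurs throughout $U'$ with probability at most
\[
\Big(q\binom qM(3/s)^M\Big)^{|U'|}\le\Big(q\Big(\frac{3e}{\gamma M}\Big)^M\Big)^{|U'|}\le e^{-M|U'|}.
\]

If all of $U$ is bad, assign to each vertex an event that occurs there. One event is assigned to at least a third of $U$. A union bound gives $3^{|U|}\exp(-q^{0.34}|U|/3)\le p^{|U|}$.
\end{proof}

\section{Coupling Independence}\label{sec:ci}

\subsection{Main result}
In this section the environment is fixed. Let $O$ be an admissible set, let $W$ be a set of sites disjoint from $O$, and let $0<z_{(v,i)}\le1/\kappa_v$ for $(v,i)\in W$. Let $\nu_{W,O}$ be the distribution on admissible sets $X$ with $O\subseteq X\subseteq O\cup W$ that has weights $\prod_{y\in X\cap W}z_y$. This family of distributions is closed under conditioning on sites and under lowering activities. It contains the hidden model of Lemma \ref{lem:hidden}.

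\begin{definition}[States and influence]
A \emph{state} is a tuple $\mathbf s=(W,O,z,x)$ as above, where $x\notin W\cup O$ is a site and $O+x$ is admissible. For a set $T$ of sites, $I(\mathbf s,T)$ is the least expected number of disagreements in $T\cap W$ over all couplings of $\nu_{W,O}$ and $\nu_{W,O+x}$.
\end{definition}

\begin{proposition}[Coupling independence]\label{prop:ci}
If $W+x$ is clean, then $I(\mathbf s,W)\le4/\gamma$.
\end{proposition}

\subsection{The exchange chain}
The chain exchanges parts of a hidden class with a color class of an independent random coloring.

Given a color $c\in[q]$, take a fresh $\sigma'\sim\mu$ and let $J$ be its class of color $c$. Recolor each $u\in J$ independently with a uniform color from $L(u)\setminus(\{c\}\cup\sigma'(N(u)))$, and call the result $\tau'$. Put
\[
\beta_u=\frac{\one[c\in L(u)]}{|L(u)\setminus(\{c\}\cup\tau'(N(u)))|}.
\]
No two recolored vertices are adjacent. Hence, given $\tau'$, the set $J$ is distributed on the independent sets of $G$ with weights $\prod_{u\in J}\beta_u$. This is Yang's hidden hard-core model \cite{Yang}. Since $\sigma'(N(u))\subseteq\{c\}\cup\tau'(N(u))$, we have
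\begin{equation}\label{eq:beta}
\beta_u\ge1/k_u(\sigma')\qquad\text{whenever }c\in L(u).
\end{equation}

\begin{definition}[Exchange chain]
One step from an admissible set $X$ is the following.
\begin{enumerate}
\item Choose $j\in\{a,b\}$ and $c\in[q]$ uniformly, and generate $J$ and $\beta$ as above.
\item A vertex is \emph{locked} if it lies in $(X_a\cup X_b)\setminus X_j$, or in some $F\in\cF$ with $F\subseteq X_a\cup X_b\cup J$.
\item Draw independent uniform $\eta_u\in(0,1)$. A vertex $u\in X_j\triangle J$ is \emph{movable} if it is not locked, $(u,j)\in W$, and
\[
\eta_u\le\beta_u/z_{(u,j)}\ \text{ when }u\in X_j,\qquad \eta_u\le z_{(u,j)}/\beta_u\ \text{ when }u\in J.
\]
\item Draw an integer $n_*$ with $\P[n_*\ge k]=1/k$ for $k\ge1$. Exchange $X_j$ and $J$ on every component of $G[X_j\triangle J]$ that has at most $n_*$ vertices, all of them movable. Then discard $J$.
\end{enumerate}
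\end{definition}

The rule depends on $W$ and $z$, but not on $O$.

\begin{lemma}[Stationarity]
The exchange chain preserves every $\nu_{W,O}$.
\end{lemma}

\begin{proof}
An exchange preserves $X_j\cup J$ and $X_j\cap J$, and it keeps both sets independent. It therefore preserves the components and the locked vertices. It changes only sites of $W$, and the locks keep $X_a$ and $X_b$ disjoint. If the new $X_a\cup X_b$ contained some $F\in\cF$, then all of $F$ would have been locked, so the old $X_a\cup X_b$ would contain $F$ as well. Thus the new set is admissible.

Now fix $j$, $c$, $\tau'$, and $n_*$. The exchange is an involution on triples consisting of $X$, $J$, and the set of movable vertices. A movable vertex $u$ contributes the factor $\min\{z_{(u,j)},\beta_u\}$ to the weight of a triple, whether it lies in $X_j$ or in $J$. So the involution preserves weights.
\end{proof}

\subsection{Path coupling}
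\begin{lemma}[One step]\label{lem:step}
Let $x=(v,i)$ be a site with $\{x\}$ clean. Let $X$ be an admissible set containing $x$, and let $X'=X-x$. Run one step from $X$ and from $X'$ with the same random choices. The expected change in $|X\triangle X'|$ is at most $-\gamma/4$ if $x\in W$, and at most $1$ if $x\notin W$.
\end{lemma}

\begin{proof}
Fix all random choices except $n_*$. Let $\varepsilon$ be the indicator that $x\in W$ and $\eta_v\le\beta_v/z_x$. Every vertex locked for $X'$ is locked for $X$. Let $t$ be the number of vertices of $X_j\triangle J$ that are locked for $X$ only. We claim that the expected change is at most
\begin{equation}\label{eq:drift}
t+\one[j=i]\,\big(|J\cap N[v]|-\varepsilon\big),
\end{equation}
where $N[v]=N(v)\cup\{v\}$.

Call a component movable if all its vertices are. Suppose that a component $K$ occurs in both chains but is movable in only one. It then contains a vertex counted by $t$, and it contributes $|K|\,\P[n_*\ge|K|]=1$. This proves \eqref{eq:drift} when $j\ne i$, since then the two chains have the same components.

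If $j=i$ and $v\in J$, the locks agree. The only difference is that $\{v\}$ is an additional component for $X'$, and exchanging it removes the disagreement. The change is at most $0$, so \eqref{eq:drift} holds.

Finally let $j=i$ and $v\notin J$. The component $K$ of $v$ for $X$ consists of $v$ and of components $K_1,\dots,K_m$ for $X'$, where $m\le|J\cap N(v)|$. If $K$ is movable for $X$, then every $K_l$ is movable for $X'$. When $n_*\ge|K|$ the two chains then agree on $K$, and otherwise each exchanged $K_l$ creates $|K_l|$ disagreements. The contribution of $K$ is
\[
\sum_{l=1}^m|K_l|\Big(\frac1{|K_l|}-\frac1{|K|}\Big)-\frac1{|K|}=m-1.
\]
If $K$ is not movable for $X$, its contribution is the number of $K_l$ that are movable for $X'$. In this case either $\varepsilon=0$, or some $K_l$ is not movable for $X'$, or $K$ contains a vertex counted by $t$. Each possibility gives \eqref{eq:drift}.

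We now sum over the $2q$ choices of $(j,c)$, using that $\sum_c\P[u\in J]=1$ for every vertex $u$. For each $F\in\cF$ containing $v$, fix a vertex $u_F\in F\setminus(X_a\cup X_b)$, which exists because $X$ is admissible. Then
\[
t\le\one[v\in J]+\sum_{F\ni v}|F|\,\one[u_F\in J].
\]
By \eqref{eq:Fsmall} and \eqref{eq:drift}, $2q$ times the expected change is at most
\begin{equation}\label{eq:total}
\deg(v)+3+4M(M+1)-\sum_c\E\varepsilon .
\end{equation}
Since $M^2=O(q^{8/9})=o(s)$, this is at most $2q$, which handles the case $x\notin W$.

If $x\in W$, then \eqref{eq:beta} and $z_x\le1/\kappa_v$ give
\[
\sum_c\E\varepsilon\ge|L(v)|\;\E\min\Big\{1,\frac{\kappa_v}{k_v(\sigma')}\Big\}\ge|L(v)|-\frac qs\,\E\big(k_v(\sigma')-\kappa_v\big)_+ .
\]
As $v$ is not bad, Proposition \ref{prop:conc} bounds the last expectation by $2D+\sqrt{8q/\gamma}\le3D$. Hence $\sum_c\E\varepsilon\ge\deg(v)+0.97s$, and \eqref{eq:total} is at most $-s/2$.
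\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ci}]
View $\nu=\nu_{W,O}$ and $\nu'=\nu_{W,O+x}$ as distributions on subsets of $W$, with exchange kernels $\mathsf P$ and $\mathsf P'$. Let $\mathsf d$ be the transportation distance for the Hamming metric. The support of $\nu$ is closed under taking subsets and contains the support of $\nu'$.

By path coupling \cite{BD} and the first case of Lemma \ref{lem:step}, $\mathsf P$ contracts $\mathsf d$ by a factor $1-\gamma/4$. The second case gives $\mathsf d(\nu'\mathsf P,\nu'\mathsf P')\le1$. Therefore
\[
\mathsf d(\nu,\nu')\le\mathsf d(\nu\mathsf P,\nu'\mathsf P)+\mathsf d(\nu'\mathsf P,\nu'\mathsf P')\le(1-\gamma/4)\,\mathsf d(\nu,\nu')+1.\qedhere
\]
\end{proof}

\section{Spatial Mixing}\label{sec:mixing}
We first prove decay of influence in clean regions. We use it to extend Proposition \ref{prop:ci} locally to states that have bad vertices far from $x$, and we then average over the environment. Let $B(x,\rho)$ denote the set of sites within distance $\rho$ of $x$, so that $|B(x,\rho)|\le2q^\rho$.

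\subsection{Decay in clean regions}
\begin{lemma}[Cutting along a shell]\label{lem:cut}
Let $\mathbf s=(W,O,z,x)$ be a state and $\rho\ge0$ an integer. Put
\[
\Sigma=W\cap\big(B(x,\rho+2)\setminus B(x,\rho)\big),\qquad W'=W\setminus B(x,\rho+2).
\]
Suppose that a coupling of the marginals of $\nu_{W,O}$ and $\nu_{W,O+x}$ on $W\setminus W'$ has, in expectation, $d_T$ disagreements in $T$ and $d_\Sigma$ disagreements in $\Sigma$. Then
\[
I(\mathbf s,T)\le d_T+d_\Sigma\max_{\mathbf s'}I(\mathbf s',T),
\]
where the maximum is over states $\mathbf s'=(W',O',z,x')$ with $x'\in\Sigma$, and is $0$ if there are none.
\end{lemma}

\begin{proof}
No minimal non-admissible set meets both $B(x,\rho)$ and $W'$. Under either distribution, the law on $W'$ given the configuration on $W\setminus W'$ is therefore that of $\nu_{W',O\cup\zeta}$, where $\zeta$ is the configuration on $\Sigma$. We can pass between two such configurations $\zeta,\zeta'$ through $\zeta\cap\zeta'$ by $|\zeta\triangle\zeta'|$ single-site changes, staying admissible throughout. The triangle inequality completes the proof.
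\end{proof}

\begin{lemma}[Decay of influence]\label{lem:clean}
If $W+x$ is clean and $\dist(x,T)>2rn$ for an integer $n\ge0$, then $I(\mathbf s,T)\le(4/\gamma)8^{-n}$.
\end{lemma}

\begin{proof}
The case $n=0$ follows from Proposition \ref{prop:ci}. For $n\ge1$, take the coupling given by that proposition. The $r$ shells with $\rho=0,2,\dots,2r-2$ are disjoint, so one of them has $d_\Sigma\le4/(\gamma r)\le1/8$. For this shell $d_T=0$ and $\dist(x',T)>2r(n-1)$. Apply Lemma \ref{lem:cut} and induction.
\end{proof}

The next lemma holds in every environment. It turns the influence of one site on a distant set into the influence of that whole set on the site.

\begin{lemma}[Removing distant sites]\label{lem:remove}
Let $A,Z\subseteq W$ with $\dist(A,Z)\ge3$, and let $T$ be the set of sites within distance $2$ of $Z$. The marginals on $A$ of $\nu_{W,O}$ and $\nu_{W\setminus Z,O}$ are at total variation distance at most
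\[
q^2\sum_{x\in A}\sup I\big((W',O',z',x),T\big),
\]
where each supremum is over states with $W'\subseteq W$.
\end{lemma}

\begin{proof}
Couple the sites of $A$ one at a time. As long as the two samples agree, their conditional laws are again a pair of the stated form. It therefore suffices to treat $A=\{x\}$, and we may assume that $O+x$ is admissible.

Multiply the activities in $Z$ by $t\in(0,1]$, and write $\one_y$ for the indicator of $y\in X$. The limit $t\to0$ gives $\nu_{W\setminus Z,O}$. Replacing each $\one_y$ by its conditional expectation given all other sites, we get
\[
\frac{d}{dt}\E_t\one_x=\frac1t\sum_{y\in Z}\Cov_t(\one_x,\one_y)=\Cov_t(\one_x,f),
\qquad f=\sum_{y\in Z}\frac{z_y}{1+tz_y}\one[X+y\text{ is admissible}].
\]
The term of $f$ indexed by $y$ depends only on $B(y,2)$, so $f$ depends only on $T$, which does not contain $x$. Changing one site changes at most $2q^2$ terms, each by at most $1/2$. Comparing the conditional means of $f$ given the two values of $\one_x$, we bound the covariance in absolute value by $q^2I((W-x,O,z',x),T)$, where $z'$ are the scaled activities. Now integrate over $t$.
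\end{proof}

\subsection{Passing the bad vertices}
Call a state \emph{regular} if $(W\cap B(x,R))+x$ is clean.

\begin{lemma}[Local coupling independence]\label{lem:local}
Every regular state satisfies $I(\mathbf s,B(x,2r))\le5/\gamma$.
\end{lemma}

\begin{proof}
Put $W_1=W\cap B(x,R)$, $W_0=W\cap B(x,R-2)$, and $A=W\cap B(x,2r)$. Let $O_*$ be $O$ or $O+x$. Then $\nu_{W,O_*}$ is a mixture of the distributions $\nu_{W_1,O_*\cup\zeta}$ with $\zeta\subseteq W\setminus W_1$. Since $\dist(\zeta,W_0)\ge3$, the distributions $\nu_{W_0,O_*\cup\zeta}$ and $\nu_{W_0,O_*}$ agree on $W_0$.

Apply Lemma \ref{lem:remove} to $\nu_{W_1,O_*\cup\zeta}$ with $Z=W_1\setminus W_0$. Here $\dist(A,T)\ge R-3-2r>2rn$ for $n=\lceil3r\ln q\rceil$, and $8^{-n}\le q^{-6r}$. As $W_1$ is clean, Lemma \ref{lem:clean} shows that the marginals on $A$ of $\nu_{W,O_*}$ and $\nu_{W_0,O_*}$ are within $q^2|A|(4/\gamma)q^{-6r}$ in total variation. Proposition \ref{prop:ci} for $W_0$ now gives
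\[
I(\mathbf s,B(x,2r))\le\frac4\gamma+2|A|^2q^2\cdot\frac4\gamma\, q^{-6r}\le\frac4\gamma+\frac{32q^{2-2r}}\gamma\le\frac5\gamma.\qedhere
\]
\end{proof}

\begin{proposition}[Decay in a random environment]\label{prop:random}
Fix a site $x$ and a set $T$ of sites with $\dist(x,T)\ge d$. Then
\[
\E\sup_{\mathbf s}I(\mathbf s,T)\le\frac{160}\gamma\,2^{-d/(2r)},
\]
where the expectation is over the environment and the supremum is over all states with last coordinate $x$.
\end{proposition}

\begin{proof}
Fix the environment and a state. We repeatedly replace the current state $\mathbf s=(W,O,z,x)$ by a maximizer $\mathbf s'=(W',O',z,x')$ in Lemma \ref{lem:cut}, choosing the shell as follows.

If $\mathbf s$ is regular, take the coupling from Lemma \ref{lem:local}. One of the shells with $\rho=0,2,\dots,2r-2$ has $d_\Sigma\le5/(\gamma r)\le1/8$, so
\begin{equation}\label{eq:short}
I(\mathbf s,T)\le\frac5\gamma\,\one[\dist(x,T)\le2r]+\frac18I(\mathbf s',T),\qquad\dist(x,x')\le2r.
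\end{equation}
Otherwise, record a bad vertex $y$ within distance $1$ of $(W\cap B(x,R))+x$. Take $\rho=R+4$ and any coupling. Since $|B(x,R+6)|\le q^{2R}$,
\begin{equation}\label{eq:long}
I(\mathbf s,T)\le q^{2R}\,\one[\dist(x,T)\le2R]+q^{2R}I(\mathbf s',T),\qquad\dist(x,x')\le2R.
\end{equation}
In this case all of $W'+x'$ is at distance at least $R+5$ from $x$, and hence at least $4$ from $y$. The sets $W+x$ strictly decrease along the iteration. So the iteration ends, and the recorded bad vertices are pairwise at distance at least $3$.

A \emph{$(g,h)$-route} is a sequence of vertices, starting at the vertex of the initial site, with $g$ short steps of length at most $2r$ and $h$ long steps of length at most $2R$, in some order. Each long step comes with a recorded vertex within distance $2R$ of its starting point, and the recorded vertices are pairwise at distance at least $3$. The route is \emph{open} if all its recorded vertices are bad. Let $\mathcal O_{g,h}$ be the event that there is an open $(g,h)$-route.

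Expand \eqref{eq:short} and \eqref{eq:long} along the iteration. Each nonzero indicator term gives an open route whose last step ends at the vertex of a site of $T$. Different terms give routes with different numbers of steps. Hence
\begin{equation}\label{eq:routes}
\sup_{\mathbf s}I(\mathbf s,T)\le\frac{40}\gamma\sum_{2rg+2Rh\ge d}8^{-g}q^{2Rh}\,\one[\mathcal O_{g,h}].
\end{equation}

There are at most $(2q^{2r})^g(2q^{4R})^h$ routes with these parameters. By Lemma \ref{lem:bad}, each is open with probability at most $p^h$. Put $\delta=1/(3r\log_2q)$. A probability is at most its $\delta$-th power, so
\[
\P[\mathcal O_{g,h}]\le(2q^{2r})^{\delta g}(2q^{4R}p)^{\delta h}\le2^g(2q^{4R}p^\delta)^h .
\]
By \eqref{eq:params}, $\delta\ln(1/p)=\Omega(q^{7/30}/\ln q)$, while $R\ln q=O(q^{1/5}\ln^2q)$. Therefore $2q^{6R}p^\delta\le4^{-R}$, and the expectation of the $(g,h)$ summand in \eqref{eq:routes} is at most $4^{-(g+Rh)}$. Every summand has $g+Rh\ge d/(2r)$, so the sum has expectation at most
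\[
2^{-d/(2r)}\sum_{g,h\ge0}2^{-(g+Rh)}\le4\cdot2^{-d/(2r)}.\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:list}]
We may assume that $\ell\ge2$. Let $A$ be the set of sites whose vertex lies in $S$, and let $Z$ be the set of sites at distance more than $\ell$ from $S$. Given the environment, let $\nu$ be the hidden model of Lemma \ref{lem:hidden}, and let $\nu_0$ be the same model with the sites of $Z$ removed.

By the assumption on the lists, exchanging $a$ and $b$ preserves the set of sites outside $Z$. It also preserves their activities and the admissibility of their subsets. So $\nu_0$ is invariant under this exchange.

The coloring $\sigma_S$ is determined by $\tau$ and $X\cap A$, and exchanging $a$ and $b$ in $X\cap A$ turns it into $(a\,b)\circ\sigma_S$. The distance to be bounded is thus at most twice the expected total variation distance between the marginals of $\nu$ and $\nu_0$ on $A$. By Lemma \ref{lem:remove} and Proposition \ref{prop:random} with $d=\ell-1$, it is at most
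\[
2q^2\cdot2|S|\cdot\frac{160}\gamma\,2^{-(\ell-1)/(2r)}\le\tfrac12q^3|S|\,e^{-\gamma\ell/120},
\]
where we used $r\le41/\gamma$ and $(\ln2)/82>1/120$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C=\max\{q_0,2^{10}\}$ and $s=q-\Delta$. Then $q\ge q_0$. If $q\le2\Delta$ we have $s\ge C\Delta^{9/10}\ge q^{9/10}$, and otherwise $s\ge q/2\ge q^{9/10}$.

Remove from the list of each $v\in\Lambda$ the colors that $\xi$ gives to its neighbors. This makes $\mu^\xi_\Lambda$ the uniform distribution of an instance on $G[\Lambda]$ with slack $s$. We may assume that $\ell\ge2$, and then all vertices within distance $\ell-2$ of $S$ have the full list $[q]$. Write $\pi$ as a product of fewer than $q$ transpositions, and apply Theorem \ref{thm:list} and the triangle inequality. The last assertion follows by averaging over $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gibbs}]
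On any finite $\Lambda$, a Gibbs measure is a mixture of the distributions $\mu^\xi_\Lambda$. Apply Theorem \ref{thm:main} to a finite set $S$ and let $\Lambda$ be a larger and larger neighborhood of $S$.

In the Potts model an edge $uv$ has weight $w+(1-w)\one[\sigma(u)\ne\sigma(v)]$, with $0\le w\le1$. Expanding the product writes each finite-volume distribution as a mixture of the distributions $\mu^\xi_\Lambda$ for spanning subgraphs of $G$. Deleting edges does not increase degrees or decrease distances, so the same bound applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sizes}]
Theorem \ref{thm:main} gives $|\E n_c-|S|/q|\le1/q$. A swap $(\alpha,K)$ changes $n_c$ only if $c\in\alpha$, and then by at most $|K\cap S|$. The sum of $|K\cap S|$ over these swaps is at most $qn_c+|S|$. Lemma \ref{lem:poincare} therefore gives
\[
\Var(n_c)\le\frac{q\,\E n_c+|S|}{2(q-\Delta)}\le\frac{2|S|+1}{2(q-\Delta)}.
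\]
Adding the squared bias proves the bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fields}]
The claim is trivial unless $0<h\le q^{-2}$. Let $\ell=\lfloor\frac12\log_q(1/h)\rfloor$, and condition on the coloring $\xi$ outside the ball $\Lambda$ of radius $\ell-1$ around $v$. The conditional law has density at least $e^{-2h|\Lambda|}$ with respect to $\mu^\xi_\Lambda$, so the two are within $2hq^\ell\le2\sqrt h$ in total variation. Theorem \ref{thm:main} adds an error of at most $q^4e^{-\gamma\ell/120}\le2q^4h^{\gamma/(240\ln q)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Boban} M.~Boban, X.~Chen, W.~Feng, H.~Guo, J.~Liu, K.~Liu, X.~Yang, and X.~Zhang. Optimal mixing of Glauber dynamics for multi-spin systems near the tree uniqueness threshold. arXiv:2612.26738.

\bibitem{BW} G.~R. Brightwell and P.~Winkler. Random colorings of a Cayley tree. In \emph{Contemporary Combinatorics}, Bolyai Society Mathematical Studies 10, 2002.

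\bibitem{BD} R.~Bubley and M.~Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. In \emph{FOCS}, 1997.

\bibitem{CV} C.~Carlson and E.~Vigoda. Flip dynamics for sampling colorings: improving $(11/6-\varepsilon)$ using a simple metric. In \emph{SODA}, 2025.

\bibitem{CCCYZ} X.~Chen, Z.~Chen, Z.~Chen, Y.~Yin, and X.~Zhang. Rapid mixing on random regular graphs beyond uniqueness. In \emph{FOCS}, 2025.

\bibitem{CFGZZ} X.~Chen, W.~Feng, H.~Guo, X.~Zhang, and Z.~Zou. Deterministic counting from coupling independence. In \emph{FOCS}, 2025.

\bibitem{CLMM} Z.~Chen, K.~Liu, N.~Mani, and A.~Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. In \emph{FOCS}, 2023.

\bibitem{DSVW} M.~Dyer, A.~Sinclair, E.~Vigoda, and D.~Weitz. Mixing in time and space for lattice spin systems: a combinatorial view. \emph{Random Structures \& Algorithms} 24, 2004.

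\bibitem{GKM} D.~Gamarnik, D.~Katz, and S.~Misra. Strong spatial mixing of list coloring of graphs. \emph{Random Structures \& Algorithms} 46, 2015.

\bibitem{Jon} J.~Jonasson. Uniqueness of uniform random colorings of regular trees. \emph{Statistics \& Probability Letters} 57, 2002.

\bibitem{KPP} A.~Kuchukova, W.~Perkins, and X.~Povill. Sampling colorings with fixed color class sizes. arXiv:2603.08259.

\bibitem{LSS} J.~Liu, A.~Sinclair, and P.~Srivastava. Correlation decay and partition function zeros: algorithms and phase transitions. \emph{SIAM Journal on Computing}, 2025.

\bibitem{MSW} F.~Martinelli, A.~Sinclair, and D.~Weitz. Glauber dynamics on trees: boundary conditions and mixing time. \emph{Communications in Mathematical Physics} 250, 2004.

\bibitem{Miz} C.~Mizgerd. The Glauber dynamics mixes rapidly on $(\Delta+2)$-colorings. arXiv:2612.51126.

\bibitem{SalasSokal} J.~Salas and A.~D. Sokal. Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem. \emph{Journal of Statistical Physics} 86, 1997.

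\bibitem{ShaoShi} S.~Shao and K.~Shi. Coupling independence implies zero-freeness. arXiv:2610.12456.

\bibitem{Vig} E.~Vigoda. Improved bounds for sampling colorings. \emph{Journal of Mathematical Physics} 41, 2000.

\bibitem{Yang} X.~Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/e)\Delta$ via hidden hard-core models. arXiv:2611.04699.

\end{thebibliography}

\end{document}
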